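\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}

\newcommand{\CP}{{\mathbb C}P^2}
\newcommand{\CPb}{\overline{{\mathbb C}P^2}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title{{\sc Exotic $S^2\times S^2$'s by surgery on one torus in the standard $S^2\times S^2$}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Knot surgery along the cusp fiber never changes the smooth structure of $S^2\times S^2$.
We show that another torus surgery does.
The standard $S^2\times S^2$ contains a null-homologous torus whose $1/k$-surgeries, $k\ge 1$, are mutually non-diffeomorphic exotic copies of $S^2\times S^2$, and the first of them is symplectic.
The same is true for $\CP\#\CPb$.
\end{abstract}

\section{Introduction.}
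\subsection{Torus surgery.}
Let $X$ be a closed, simply connected, oriented 4-manifold, and let $\Lambda\subset X$ be a null-homologous torus with meridian $u$.
Let $m\subset\partial\nu(\Lambda)$ be a push-off of an essential simple closed curve on $\Lambda$, and assume that $m$ is null-homologous in $X-\nu(\Lambda)$.
The {\it $1/k$-surgery} along $(\Lambda,m)$ is
$$X_k:=[X-\nu(\Lambda)]\cup T^2\times D^2,\qquad \{\text{pt}\}\times\partial D^2\mapsto u-km .$$
Thus $X_0=X$.

Can one make $S^2\times S^2$ exotic by cutting out a torus?
M. Akaho proposed Fintushel--Stern's knot surgery \cite{FS1} along the fiber of the achiral elliptic fibration on $S^2\times S^2$.
S. Akbulut \cite{Ak} showed that the trefoil gives back the standard manifold, and M. Tange \cite{Ta} proved this for all knots.
In the other direction, R. Fintushel and R. Stern \cite{FS2} found null-homologous tori in the standard $\CP\#j\CPb$, $2\le j\le 7$, whose surgeries give infinitely many smooth structures.
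Their construction does not reach $b_2=2$.

Exotic manifolds with $b_2=2$ have appeared only very recently.
R. \.I. Baykur \cite{B1} showed that several candidates are aspherical, and then used a non-aspherical model to construct exotic copies of $\#^3S^2\times S^2$ \cite{B2}.
P. Kronheimer and Z. Szab\'o, building on a construction of Alp\"oge and Claude, have given exotic symplectic copies of $S^2\times S^2$ and $\CP\#\CPb$ respectively; see the account in \cite{P}, which constructs such manifolds by Lefschetz pencils.
So the existence of exotic copies is not new.
Our result is that they can be reached from the {\it standard} smooth structure by a single torus surgery.

\begin{theorem}\label{main}
Let $X$ be the standard $S^2\times S^2$ or the standard $\CP\#\CPb$.
There is a pair $(\Lambda,m)$ in $X$ with the following properties.
\begin{enumerate}
\item Every $X_k$ is homeomorphic to $X$.
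\item If $|k|\neq|l|$, then $X_k$ and $X_l$ are not diffeomorphic. In particular $X_k$ is exotic for $k\neq0$.
\item $X_1$ and $X_{-1}$ are symplectic.
\end{enumerate}
\end{theorem}

\subsection{Stabilization.}
Since $X_0$ is standard, these manifolds dissolve after one stabilization.

\begin{theorem}\label{stab}
For every $k$, the manifold $X_k\#\CP\#\CPb$ is diffeomorphic to $\#^2\CP\#^2\CPb$.
If $k$ is even or $X=\CP\#\CPb$, then $X_k\#S^2\times S^2$ is diffeomorphic to $X\#S^2\times S^2$.
\end{theorem}

\subsection{The method.}
In Sections~\ref{sum} and \ref{constr} we glue a symplectic manifold $M$ from three surface bundles over $T^2$.
Three corners come together around one torus, and five around another.
Surgeries on a Lagrangian torus of $M$ give the manifolds $X_k$.
They are simply connected by Section~\ref{group}.
In Section~\ref{standard} we identify $X_0$ by cancelling handles of a 5-manifold which it bounds.
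The theorems are proved in Section~\ref{proofs}.

Gluing along corners is M. Symington's generalized symplectic sum \cite{Sy}, on which the pinwheels of \cite{FS2} are based.
Braided tori were used in this way by A. Akhmedov and B. D. Park \cite{AP}.
The passage from $M$ to an infinite family is the reverse engineering of \cite{FPS}, and the advice to look for a non-aspherical model is Baykur's \cite{B2}.
I have not been able to compare our pieces with those of Alp\"oge--Claude, Kronheimer, Szab\'o or \cite{BT}, and they may overlap.
The proof uses none of the recent constructions.

Paths are composed from left to right, and $[g,h]=ghg^{-1}h^{-1}$.

\section{Gluing along corners.}\label{sum}
Let $\widehat W$ be a closed symplectic 4-manifold with finitely many symplectic surfaces, called {\it divisors}.
We assume that each divisor has a symplectic product neighborhood, and that at a crossing the two products give the same chart $D^2\times D^2$.
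The real oriented blow-up $W$ of $\widehat W$ along the divisors is a symplectic manifold with corners.
A divisor gives a {\it face} $\Sigma\times S^1$, where $\Sigma$ is the divisor blown up at its crossings.
Near the face
$$\omega=\omega_\Sigma+d\rho\wedge d\theta,\qquad \rho\ge0,$$
and near a circle of $\partial\Sigma$ we have $\omega_\Sigma=d\rho_1\wedge d\theta_1$, $\rho_1\ge0$.
A crossing gives a {\it corner} $T^2$.
Its coordinate circles are the positive meridians of the two divisors.

A {\it gluing} of two faces is a diffeomorphism
$$\Sigma\times S^1\to\Sigma'\times S^1,\qquad (p,\theta)\mapsto(f(p),-\theta+g(p)),$$
where $f$ preserves the area form and $g:\Sigma\to S^1$.
Near each boundary circle we require that $f$ is the identity in the coordinates $(\rho_1,\theta_1)$, and that $g=j\theta_1$ for some integer $j$.

We will specify gluings on fundamental groups, based at the origin of a corner.
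Suppose that an isomorphism inverts the circle fiber.
Suppose also that, modulo the fiber, it takes the based boundary loop to the based boundary loop, and the other boundary loops to conjugates of boundary loops, respecting orientations.
If $\Sigma$ and $\Sigma'$ have the same area, then this isomorphism is induced by a gluing, by the theorems of Dehn--Nielsen--Baer and Moser.

When all faces of a collection of pieces are glued in pairs, the corners fall into cycles.
A cycle {\it closes up} if the following two conditions hold.
First, the gluings identify the groups $H_1$ of its corners with one lattice ${\mathbb Z}^2$, without monodromy.
Second, the cones
$$\{\xi\in{\rm Hom}({\mathbb Z}^2,{\mathbb R})\mid \xi\ge0\text{ on both meridians of the corner}\}$$
tile the plane.

\begin{lemma}[cf. \cite{Sy}]\label{glue}
If every cycle closes up, then the union of the pieces is a closed symplectic manifold.
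Near a cycle it is $T^2\times{\mathbb R}^2$, and the pieces are the products of $T^2$ with the cones.
\end{lemma}

\noindent{\bf Proof.}
Let $\phi_\rho$ be the flow of the vector field $v$ on $\Sigma$ with $i_v\omega_\Sigma=dg$.
Extend the gluing to small $|\rho|$ by
$$p'=f(\phi_\rho(p)),\qquad\theta'=-\theta+g(p),\qquad\rho'=-\rho .$$
The form $\omega_{\Sigma'}$ pulls back to $\omega_\Sigma+d\rho\wedge dg$, and $d\rho'\wedge d\theta'$ pulls back to $d\rho\wedge d\theta-d\rho\wedge dg$.
So the map is symplectic.
Near a corner it is
$$(\theta_1,\theta;\rho_1,\rho)\mapsto(\theta_1,j\theta_1-\theta;\rho_1+j\rho,-\rho),$$
the cotangent lift of a linear automorphism of $T^2$.
By assumption these linear maps fit the corners of a cycle together to form a neighborhood of the zero section of $T^*T^2$.
\hfill$\Box$

\section{The construction.}\label{constr}
\subsection{Three pieces.}
Let $E$ be a disk and $h$ an area-preserving half twist of $E$.
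It is the identity near $\partial E$, and is the rotation by $\pi$ on a smaller disk, in which it exchanges two points $p,q$.
We use three flat bundles over a torus of area $1$.
\begin{itemize}
\item $\widehat W_0$ has fiber $T^2\supset E$ of area $2$.
Its two monodromies are $h$ and an area-preserving Dehn twist $\tau$ supported away from $E$.
The divisors are a fiber $F_0$ and the flat bisection $B_0$ through $p,q$.
\item $\widehat W_1$ has fiber $S^2\supset E$ of area $1$, and monodromies $h$ and the identity.
The divisors are a fiber $S_1$, the flat bisection $B_1$ through $p,q$, and a flat section $T_1$ outside $E$.
\item $\widehat W_2$ is a copy of $\widehat W_1$. We call its fiber, bisection and section $S_2$, $F_2$ and $T_2$.
\end{itemize}
The assumptions of Section~\ref{sum} hold, because $h^2$ is the identity near $p$ and $q$.
Divisors with the same letter have the same area, and we will glue their faces.

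The piece $W_1$ is a bundle of pairs of pants over a punctured torus.
Choose base loops $x,y$, with monodromies $h$ and the identity, so that $\mu=[x,y]$ is a positive meridian of $S_1$.
Let $a,b,c$ be positive meridians in the fiber around $p$, $q$ and $T_1$, with $cba=1$.
For a suitable sign of the half twist, $\pi_1(W_1)$ has the relations
\begin{equation}\label{block}
[y,a]=[y,b]=[x,c]=1,\qquad xbx^{-1}=a .
\end{equation}
Hence $xax^{-1}=a^{-1}ba$, and $x^2$ acts on $\gen{a,b}$ as conjugation by $c$. Put
$$w=c^{-1}x^2,\qquad \hat\mu=x\mu x^{-1}.$$
Then $w$, $y$ and $\mu$ centralize $\gen{a,b}$, and $[w,y]=\hat\mu\mu$.

We name the corners $a,b,c$.
For each corner $e$ we fix the path $\varepsilon_e$ from the base point along which its group is $\gen{e,\mu}$.
The groups of the faces are
$$S_1:\ \gen{\mu}\times\gen{a,b},\qquad T_1:\ \gen{c}\times\gen{x,y},\qquad B_1:\ \gen{a}\times\gen{w,y,\mu}.$$
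The last one is the centralizer of $a$.
A path in this face from the corner $a$ to the corner $b$ carries the fiber $a$ to the fiber $b$.
So we can take it to be $x\varepsilon_b$, and the second boundary group of the face is $\gen{a,\hat\mu}$.
For $W_2$ we use the same letters with primes.

In $W_0$ let $u,r$ be the base loops, with monodromies $h,\tau$, and let $\alpha,\beta$ be the meridians around $p,q$.
Then $u,r,\alpha,\beta$ satisfy the same relations as $x,y,a,b$.
The fiber has two more generators $z_1,z_2$, chosen so that
\begin{equation}\label{nil}
[z_1,z_2]=\beta\alpha,\quad [u,z_1]=[u,z_2]=1,\quad rz_1r^{-1}=z_1z_2,\quad [r,z_2]=1 .
\end{equation}
Put $\nu=[u,r]$, $\hat\nu=u\nu u^{-1}$ and $t=\beta\alpha u^2$.
The corners are named $\alpha,\beta$, and the groups of the faces are
$$F_0:\ \gen{\nu}\times\gen{z_1,z_2,\alpha},\qquad B_0:\ \gen{\alpha}\times\gen{t,r,\nu}.$$

\subsection{The manifold $M$.}
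Fix $n\in\{0,1\}$. We glue the faces by the following isomorphisms.
The first three are based at the corners $\alpha,a,a'$, and the last at $c,c'$.
\begin{equation}\label{gl}
\begin{array}{lllll}
B:&\alpha\mapsto a^{-1},&\nu\mapsto\mu a^{-1},&t\mapsto y^{-1}a^{-2},&r\mapsto ywy^{-1},\\[2pt]
F:&\nu\mapsto a'^{-1},&\alpha\mapsto\mu'a'^{-1},&z_1\mapsto w',&z_2\mapsto y',\\[2pt]
S:&\mu\mapsto\mu'^{-1},&a\mapsto a'\mu'^{-1},&c\mapsto b'\mu'^{\,1-n},&\\[2pt]
T:&c\mapsto c'^{-1},&x\mapsto x'y'x'^{-1},&y\mapsto x'^{-1}.&
\end{array}
\end{equation}
Since $[y^{-1},ywy^{-1}]=[w,y]$ and $[x'y'x'^{-1},x'^{-1}]=[x',y']$, the remaining boundary loops are mapped by
\begin{equation}\label{gl2}
B:\ \hat\nu\mapsto\hat\mu a,\qquad F:\ \beta\mapsto\hat\mu'a',\qquad S:\ b\mapsto b'^{-1}c'b'\mu'^{\,n},\qquad T:\ \mu\mapsto\mu' .
\end{equation}
So all four isomorphisms are induced by gluings.

There are two cycles of corners, a {\it triangle} and a {\it pentagon}.
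In the table we write their meridians additively, in the bases $(\alpha,\nu)$ and $(\beta,\nu)$ respectively, and put $\sigma=\beta+\nu$.
\begin{center}
\begin{tabular}{|c|c||c|c|}
\hline
Triangle&Meridians&Pentagon&Meridians\\
\hline
$\alpha$&$\alpha,\quad\nu$&$\beta$&$\beta,\quad\nu$\\
$a$&$a=-\alpha,\quad\mu=\nu-\alpha$&$b$&$b=-\beta,\quad\mu=\sigma$\\
$a'$&$a'=-\nu,\quad\mu'=\alpha-\nu$&$c'$&$c'=-\beta+n\sigma,\quad\mu'=-\sigma$\\
&&$c$&$c=\beta-n\sigma,\quad\mu=-\sigma$\\
&&$b'$&$b'=-\nu,\quad\mu'=\sigma$\\
\hline
\end{tabular}
\end{center}
The entries agree with (\ref{gl}) and (\ref{gl2}) across every face, and in each column the cones tile the plane.
By Lemma~\ref{glue} we obtain a closed symplectic manifold $M$.
Its Euler characteristic is $\chi(W_0)+\chi(W_1)+\chi(W_2)=2+1+1=4$.

\subsection{The manifolds $X_k$.}
Let $\zeta\subset T^2-E$ be a simple closed curve parallel to $z_1$.
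Parallel transport of $\zeta$ over a circle parallel to $u$ sweeps out a Lagrangian torus $L$ in the interior of $W_0$.
In the same way, a curve parallel to $z_2$ and the loop $r$ give a Lagrangian torus $L^*$, which meets $L$ transversely once.

Let $m$ be the meridian of $L$, and write $u$ also for the flat push-off of the $u$-circle of $L$.
We define
$$X_k:=[M-\nu(L)]\cup T^2\times D^2,\qquad\{\text{pt}\}\times\partial D^2\mapsto u-km,$$
and we let $\Lambda$ be the core torus of $X_0$.
The flat framing is the Lagrangian framing.
Hence $X_{\pm1}$ are Luttinger surgeries on $M$, and they are symplectic \cite{ADK}.

\section{The fundamental group.}\label{group}
\begin{proposition}\label{pi1}
Every $X_k$ is simply connected.
\end{proposition}

\noindent{\bf Proof.}
{\it Generators and relations.}
Cut $W_0$ along the fibers over the circle under $L$.
We recover $W_0-L$ by regluing along the complement of $L$ in that hypersurface, which is connected.
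Hence $\pi_1(W_0-L)$ is generated by $u,r,z_1,z_2,\alpha,\beta$.
All relations listed for $W_0$ survive, except $[r,z_2]=1$.
Base $\partial\nu(L)$ by a path which lies over an initial segment of $r$ and avoids $E$.
Then the push-off is $u$, and the punctured torus $L^*$ shows that $m$ is conjugate within $\gen{r,z_1,z_2}$ to $[r,z_2]^{\pm1}$.
In $G=\pi_1(X_k)$ we therefore have
\begin{equation}\label{lut}
u=m^k\in\gen{r,z_1,z_2}.
\end{equation}

We base $G$ at the origin of the triangle torus.
The first three rows of (\ref{gl}) become equalities in $G$.
The face $T$ gives one more generator $s=\varepsilon_{c'}\varepsilon_c^{-1}$, with
\begin{equation}\label{hnn}
scs^{-1}=c'^{-1},\quad sxs^{-1}=x'y'x'^{-1},\quad sys^{-1}=x'^{-1},\quad s\mu s^{-1}=\mu'=\mu^{-1}.
\end{equation}

The pentagon gives one more relation.
Write $\simeq$ for homotopy of paths from the base point to the pentagon torus, with the end free on that torus.
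A boundary subgroup of a face group is its own normalizer, so it determines the path to that boundary torus.
Thus (\ref{gl}) and (\ref{gl2}) give
$$u\varepsilon_\beta\simeq x\varepsilon_b,\quad \varepsilon_\beta\simeq x'\varepsilon_{b'},\quad
\varepsilon_c\simeq\varepsilon_{b'},\quad\varepsilon_b\simeq b'^{-1}\varepsilon_{c'},\quad\varepsilon_{c'}\simeq s\varepsilon_c .$$
Hence $\varepsilon_b\simeq b'^{-1}sx'^{-1}u^{-1}x\,\varepsilon_b$, that is,
\begin{equation}\label{pent}
s=b'\lambda\,x^{-1}ux'\qquad\text{for some }\lambda\in\gen{b,\mu}.
\end{equation}

{\it An abelian normal subgroup.}
Let $P=\gen{a,b}$, $P'=\gen{a',b'}$ and $A=\gen{P,\mu}$ in $G$.
By the gluing $S$ we also have $A=\gen{P',\mu}=\gen{P,P'}$.
Put $g=c$ if $n=1$, and $g=b$ if $n=0$.
Then $g\in P\cap P'$ and $P=\gen{a,g}$.

As an element of $P$, $g$ commutes with $\mu$ and with $r=ywy^{-1}$.
As an element of $P'$, it commutes with $z_1=w'$ and $z_2=y'$.
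By (\ref{lut}) it commutes with $u$.
So it commutes with $\nu=[u,r]$, and with $a=\nu^{-1}\mu$.
Thus $P$ is abelian, and so is $A$.
In particular, conjugation by $x$ exchanges $a$ and $b$, and conjugation by $x'$ exchanges $a'$ and $b'$.

If $n=1$, then $b'=c$ commutes with $u$ and $x$.
So (\ref{pent}) gives $sa's^{-1}=b'$, while (\ref{hnn}) gives $sb's^{-1}=c'^{-1}$.
Hence $s$ normalizes $P'$.
If $n=0$, then $b=c'$ commutes with $x'$ and $u$.
So $sbs^{-1}=a$ and $scs^{-1}=b^{-1}$, and $s$ normalizes $P$.
In both cases $s$ normalizes $A$, because it inverts $\mu$.

Now $\Gamma=\gen{x,y}$ normalizes $P$, and $\Gamma'=\gen{x',y'}=s\Gamma s^{-1}$ normalizes $P'$.
By the previous paragraph, one of $\Gamma,\Gamma'$ normalizes both $P$ and $P'$, hence $A$.
Conjugating by $s^{\pm1}$, we see that the other one normalizes $A$ too.
By (\ref{gl}) and (\ref{pent}), $G$ is generated by $A,\Gamma,\Gamma'$ and $s$.
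So $A$ is normal.

{\it The quotient.}
In $G/A$ we have $[x,y]=[x',y']=1$ and
$$u^2=y^{-1},\quad r=x^2,\quad z_1=x'^2,\quad z_2=y'=sxs^{-1},\quad s=x^{-1}ux'.$$
Put $v_i=s^iu^2s^{-i}$, so that $v_1=x'$.
The element $v_0$ commutes with $x$, $u$ and $z_1=v_1^2$.
Hence $s^{-1}v_0s=v_1^{-1}v_0v_1$, and for all $i$
$$v_{i-1}=v_{i+1}^{-1}v_iv_{i+1},\qquad[v_i,v_{i+1}^2]=1 .$$
It follows that conjugation by $v_2$ exchanges $v_0$ and $v_1$.
Applying it to $[v_0,v_1^2]=1$, we get $[v_1,v_0^2]=1$.
Then $v_{-1}^2=v_1^{-1}v_0^2v_1=v_0^2$, and so $z_1=v_1^2=v_0^2$.
This element commutes with $x$, hence with $r$.
Now $rz_1r^{-1}=z_1z_2$ gives $z_2=1$.
Therefore $y'=x=r=1$, then $m=u=1$, and finally $y=x'=s=1$.

Thus $G=A$ is abelian.
The commutators $\mu$ and $\nu$ vanish, so $a=1$, and its conjugate $b$ vanishes too.
Hence $G=1$.
\hfill$\Box$

\section{The manifold $X_0$ is standard.}\label{standard}
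\begin{proposition}\label{std}
$X_0$ is diffeomorphic to $S^2\times S^2$ if $n=1$, and to $\CP\#\CPb$ if $n=0$.
\end{proposition}

\subsection{Surgery along a surface.}
Let $D$ be a closed oriented surface with trivialized normal bundle in a 4-manifold, and write $D=\partial H$ with $H$ a handlebody.
The {\it surgery along $D$} replaces $D\times D^2$ by $H\times S^1$.
Its trace is made of one 2-handle for each disk of a meridian system of $H$, and one 3-handle.

So the surgery can be done in steps.
For a meridian $\ell$, we surger a push-off of $\ell$, framed by $D$ and the trivialization.
Then $\ell$ bounds a compressing disk, and we compress $D$ along it.
After all meridians have been used, $D$ has become a sphere, and we surger this sphere.
Here a {\it compressing disk} is the core of a 3-dimensional 2-handle attached to $D$.

\begin{lemma}\label{dual}
Let $\Delta_1,\Delta_2$ be compressing disks for $D$ with disjoint interiors, whose boundaries meet transversely at one point.
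Then the two compressed surfaces are related by an ambient isotopy supported near $\Delta_1\cup\Delta_2$.
\end{lemma}

\noindent{\bf Proof.}
Turn one disk around $D$ near the crossing, until the disks leave $D$ in opposite normal directions.
Thicken the punctured torus $\nu(\partial\Delta_1\cup\partial\Delta_2)\subset D$ and add the two 2-handles.
The result is a 3-ball.
Both compressions turn the punctured torus into a spanning disk of this ball, with the same boundary.
\hfill$\Box$

\subsection{Complete systems.}
A family of disjoint 2-spheres of square $0$ in a closed 4-manifold $N$ is {\it complete} if surgery on all of them gives a connected sum of copies of $S^1\times S^3$.
Equivalently, $N$ bounds a 5-dimensional handlebody with handles of index at most $2$, and the spheres are the belt spheres of the 2-handles.
The {\it word} of a sphere is the class of the attaching circle in the free group of the 1-handles.
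We use three elementary facts.
\begin{itemize}
\item[(a)] Complete systems can be combined under connected sums and self-sums.
After a surgery on a loop, we get a complete system by adding the belt sphere. Its word is the class of the loop.
\item[(b)] A system stays complete if one sphere is tubed, along any arc, to a parallel copy of another.
Indeed the copy bounds a small 3-ball after the other sphere is surgered.
\item[(c)] Let $Y$ be a compact 3-manifold, and let $\delta_i$ be proper arcs whose exterior is a handlebody.
Then the {\it spun arcs} $\partial(\delta_i\times D^2)$ are complete in $\partial(Y\times D^2)$.
Their words are the meridians of the arcs.
\end{itemize}

\begin{lemma}\label{cancel}
Suppose that a complete system of $N$ contains $R_0,G_1,G_2,G_3$.
Let $R_1,R_2,R_3$ be spheres of square $0$, disjoint from each other and from $R_0$.
Assume that $R_i$ meets $G_i$ transversely once, and that $R_j\cap G_i=\emptyset$ for $j>i$.
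Then the surgery of $N$ along $R_0,\dots,R_3$ bounds the handlebody obtained by omitting the 2-handles of $R_0,G_1,G_2,G_3$.
\end{lemma}

\noindent{\bf Proof.}
Removing the 2-handle of $R_0$ performs the surgery along $R_0$.
Attach 3-handles along $R_1,R_2,R_3$.
In this order they cancel the 2-handles of $G_1,G_2,G_3$, and no cancellation affects the later attaching spheres.
\hfill$\Box$

\subsection{Opening the faces.}
Consider one of the four glued faces $\Sigma\times S^1\subset X_0$.
Let $H$ be the product of an interval with $\Sigma$ minus a collar of its boundary.
Then $H\times S^1$ is embedded in $X_0$, and we replace it by $\partial H\times D^2$.
Doing this for all faces, we get a manifold $N$ with disjoint surfaces $D_B,D_F,D_S,D_T$.
The manifold $X_0$ is the surgery of $N$ along them.
The meridians of $H$ are the doubles of arcs which cut $\Sigma$ into a disk.

Near a cycle of corners we have removed from $T^2\times{\mathbb R}^2$ the part over a thin half strip along each ray.
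Over the boundary of the half strip, the circle fiber of that face is collapsed.
An arc across a cone, joining two neighboring half strips, is therefore covered by a 3-sphere.
We call it a {\it neck}, and name it after the corner.

Cut $N$ along the eight necks and cap off with balls.
We obtain five closed manifolds.
Three of them are $\widehat W_1$, $\widehat W_2$, and the manifold $Z_0$ obtained from $\widehat W_0$ by the surgery on $L$ which kills $u$.
In these, the necks surround the crossings of the divisors.
The other two are $T^2$-manifolds $N_3$ and $N_5$ over polygons.
Their edges and collapsed circles, in cyclic order, are
$$N_3:\ (B,S,F)=(\alpha,\nu-\alpha,\nu),\qquad N_5:\ (F,B,S,T,S)=(\nu,\beta,\sigma,c,\sigma).$$
Each of the four surfaces consists of its two divisors and the spheres over its edges, joined through the necks.

The sphere over an edge with circle $f$ has square $\pm j$ if the neighboring circles satisfy $f_+\pm f_-=jf$ \cite{OR}.
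So $N_3$ is $\CP$ or $\CPb$, and the spheres $e_3\subset N_3$ and $e_5\subset N_5$ over the $B$-edges have square $\pm1$.
Their squares are opposite, because $D_B$, $B_0$ and $B_1$ have square $0$.
Blowing down $e_5$ deletes its edge and leaves an $S^2$-bundle $N_4$ over $S^2$.
Since $c+\nu=(1-n)\sigma$, the bundle has a section of square $\pm(1-n)$.
Thus
\begin{equation}\label{parity}
N_4\text{ is the trivial bundle if and only if }n=1 .
\end{equation}

\subsection{The two bisections.}
The half twist $h$ is isotopic to the identity relative to $\partial E$.
So $\widehat W_0=Y\times S^1_u$, where $Y$ is the mapping torus of $\tau$.
Here $L=\zeta\times S^1_u$, with $\zeta$ in one fiber of $Y$, and $F_0$ is another fiber of $Y$ times a point.
The bisection is $B_0=J\times S^1_r$, where $J\subset E\times S^1_u$ is the closed 2-braid with one crossing.
Putting $Y_\zeta=Y-\nu(\zeta)$, we have
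$$Z_0=\partial(Y_\zeta\times D^2).$$

Choose a point $o\in\zeta$ near $E$ and outside the support of $\tau$.
Let $\zeta'$ be a curve parallel to $z_2$, in the same fiber as $\zeta$, which meets $\zeta$ only at $o$.
The exterior of $\zeta\cup\zeta'\cup(\{o\}\times S^1_r)$ in $Y$ is a handlebody, with generators $r,z_1,z_2$.
The section $\{o\}\times S^1_r$ and the curve $\zeta'$ give two arcs in $Y_\zeta$.
By (c), their spun arcs $G_F$ and $G'$ are complete in $Z_0$, with words
$$[z_1,z_2]\qquad\text{and}\qquad rz_1r^{-1}(z_1z_2)^{-1}.$$
The sphere $G_F$ meets $F_0$ once, and both spheres miss $B_0$.

\begin{lemma}\label{b0}
The curve $C_0=J\times\{\text{pt}\}\subset B_0$ at the level of $\zeta$ bounds a compressing disk $\Delta$, disjoint from $F_0$, $G_F$ and $G'$.
The push-off of $C_0$ along $\Delta$ is $t\alpha^{-2}$.
The compressed sphere $B_0^*$ is a tube sum of two parallel copies of $G_F$.
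\end{lemma}

\noindent{\bf Proof.}
In the fiber of $\zeta$, enlarge $E$ to a disk $E^+$ which meets $\partial Y_\zeta$ in an arc near $o$ and avoids $\zeta'$.
The part of $Z_0$ over $E^+$ is a 3-ball.
In this ball $E\times S^1_u$ is an unknotted solid torus with preferred longitude $u$.
The circles $\{p,q\}\times S^1_u$ bound disjoint disks, obtained by spinning arcs from $p$ and $q$ to $\partial Y_\zeta$.
The unknot $J$ bounds the union $\Delta$ of these disks and one half-twisted band.

Since $B_0$ is a product in the $r$-direction, $\Delta$ is a compressing disk.
In the first homology of the complement of $J$ in the ball, $u=0$ and $t=2\alpha$.
So $t\alpha^{-2}$ is the Seifert longitude.

Let $I$ be the complement in $S^1_r$ of a short interval around the level of $\zeta$.
Then $B_0^*=(J\times I)\cup(\Delta\times\partial I)$.
Without the band, the same formula gives two spun arcs parallel to $G_F$.
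The product of the band with $I$ is a 3-dimensional 1-handle joining them.
\hfill$\Box$\\

We now carry out part of the surgery along $D_B$.
Regard $C_0$ as a curve on the base $\Sigma$ of the face $B$, and let $C_1\subset B_1$ be its second copy on $D_B$.
Trivialize the face so that the horizontal lift of $C_0$ is $t\alpha^{-2}$.
By (\ref{gl}), the horizontal lift of $C_1$ is then $y^{-1}$.

Cut $\Sigma$ into a disk by three arcs.
The first runs from the boundary $\alpha$ to itself, parallel to $C_0$.
The second runs from $\alpha$ to itself and meets $C_0$ once.
The third runs from $\alpha$ to $\beta$ and misses $C_0$.
Let $\ell_1,\ell_2,\ell_3\subset D_B$ be their doubles.
The curves $\ell_1,C_0,C_1$ bound a pair of pants disjoint from $\ell_3$.

First surger $\ell_2$.
By Lemma~\ref{dual}, we may compress $D_B$ along $\Delta$ instead of the new disk, without moving the other three surfaces.
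This replaces $B_0$ by $B_0^*$.
On the new surface $\ell_1$ is isotopic to $C_1$.
The isotopy respects framings, because $\Delta$ induces the chosen trivialization along $C_0$.

Next surger $C_1$.
Write $\widehat W_1=Y_1\times S^1_y$, where $Y_1\cong S^1\times S^2$ is the mapping torus of $h$.
Then $B_1$ is the product of $S^1_y$ with a closed 2-braid with one crossing, and $C_1$ is a circle $\{\text{pt}\}\times S^1_y$ with the product framing.
So $\widehat W_1$ becomes
$$Z_1=\partial(Y_1^\circ\times D^2),\qquad Y_1^\circ=Y_1-(\text{open ball}),$$
and $B_1$ becomes the spun arc $B_1^*$ of the braid, cut open at the ball.

Take the ball at the crossing of the braid, away from $S_1$ and $T_1$.
Let $\delta\subset Y_1^\circ$ be a straight arc going once around the $x$-direction, parallel to the two strands.
Its exterior is a solid torus.
So its spun arc $G_S$ is complete in $Z_1$, and the free group is $\gen{x}$.
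The sphere $G_S$ meets $S_1$ once and misses $T_1$ and $B_1^*$.
The opened braid consists of two parallel copies of $\delta$, joined by an arc parallel to $\partial Y_1^\circ$.
Hence $B_1^*$ is a tube sum of two parallel copies of $G_S$.

Let $N'$ be $N$ with $\widehat W_1$ replaced by $Z_1$.
Let $D_B'\subset N'$ be the torus formed by $B_0^*,e_3,B_1^*,e_5$, joined cyclically through the necks $\alpha,a,b,\beta$.
Its meridian is $\ell_3$.
We have shown that $X_0$ is obtained from $N'$ by the surgery on the loop $\ell_2$ and the surgeries along $D_B',D_F,D_S,D_T$.

\subsection{Cancelling the handles.}
\noindent{\bf Proof of Proposition~\ref{std}.}
Let $G_T$ be a general fiber of $\widehat W_2\cong T^2\times S^2$.
It is complete in $\widehat W_2$, with free group $\gen{x',y'}$, and it meets $T_2$ once.
Let $G_4$ be a general fiber of $N_4$.
It is complete in $N_4$, and its word is trivial.

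Compress $D_B'$ along a disk in the neck $\beta$, and call the resulting sphere $G_B$.
A connected sum of surfaces through a neck is a tube sum of the surfaces pushed off that neck.
So $G_B$ is a tube sum of $e_3$, $e_5$, two parallel copies of $G_F$ and two parallel copies of $G_S$.
By sliding the feet of the tubes, we may assume that one tube joins $e_3$ directly to $e_5$.

The sphere $e_3\#e_5$ is a fiber of a summand $\CP\#\CPb$, and surgery on it blows down both $e_3$ and $e_5$.
By (a) and (b), the system
$$G_B,\ G_F,\ G_S,\ G_T,\ G',\ G_4$$
is complete in $N'$.
The meridian of $G_B$ is trivial in its free group, and this group is
$$\gen{r,z_1,z_2}*\gen{x}*\gen{x',y'}*\Pi .$$
Here $\Pi$ is the fundamental group of the graph whose five vertices are the summands and whose eight edges are the necks.

Now surger $\ell_2$, $\ell_3$ and the seven meridians of $D_F,D_S,D_T$, and add the nine belt spheres to the system.
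The four surfaces become disjoint spheres $R_B,R_F,R_S,R_T$, and surgery on these gives $X_0$.
The loop $\ell_3$ crosses the neck $\beta$ once.
By Lemma~\ref{dual}, an ambient isotopy which does not move $G_F,G_S,G_T$ carries $G_B$ to $R_B$.
So we may assume $G_B=R_B$.

The sphere $G_F$ meets $R_F$ once and misses $R_S,R_T$.
The sphere $G_S$ meets $R_S$ once and misses $R_T$.
The sphere $G_T$ meets $R_T$ once.
By Lemma~\ref{cancel}, $X_0$ bounds a 5-dimensional handlebody $V$ with ten 1-handles and eleven 2-handles.
The 2-handles are those of $G'$, $G_4$ and the nine loops.

Homotopic circles in a 4-manifold are isotopic.
So a 2-handle whose word is conjugate to a generator, or to its inverse, cancels that 1-handle, and the generator is erased from the other words (cf.\ \cite{AC}).
If an arc has both ends at one corner, then its double is a product of conjugates of the two curves obtained by closing the arc in the two divisors.
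For the face $T$ we choose the arcs which close up to $y$ and $x$.
For the face $F$ we choose those which close up to $z_1$ and $z_2$, and one arc from $\alpha$ to $\beta$.
We cancel in the following order.
\begin{enumerate}
\item The arc $y$ of $T$.
The loop $y$ is trivial in $Z_1-G_S$.
On the other side we get a simple closed curve homologous to $\pm x'$ in the once-punctured torus $T_2-G_T$.
Such a curve is conjugate to $x'^{\pm1}$. This cancels $x'$.
\item The arc $z_1$ of $F$.
In the once-punctured torus $F_0-G_F$ it is conjugate to $z_1^{\pm1}$.
On the other side it is a word in $x',y'$ with exponent sum $0$ in $y'$, and this word is now trivial.
This cancels $z_1$.
\item The word of $G'$ cancels $z_2$.
\item The arc $z_2$ of $F$ cancels $y'$.
\item The arc $x$ of $T$ cancels $x$.
\item The loop $\ell_2$ cancels $r$.
\item Only $\Pi$ is left.
Take the necks $\alpha,a,a',\beta$ as a spanning tree, so that the necks $b,b',c,c'$ generate $\Pi$.
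The loop $\ell_3$ crosses the necks $\alpha,\beta,b,a$, and cancels $b$.
The third loop of $F$ crosses $\alpha,\beta,b',a'$, and cancels $b'$.
The two loops of $S$ cross $a,b,c',a'$ and $a,c,b',a'$, and cancel $c'$ and $c$.
\end{enumerate}
Only the 2-handle of $G_4$ remains.
So $V$ is a $D^3$-bundle over $S^2$, and $X_0$ is an $S^2$-bundle over $S^2$.

A general section of $N_4$ meets $G_4$ once and misses the rest of the system.
It is therefore homologous to the cycle carried by the 2-handle of $G_4$, which generates $H_2(V)$.
The value of $w_2(V)$ on this cycle is the square of the section modulo $2$.
The proposition follows from (\ref{parity}).
\hfill$\Box$

\section{The exotic structures.}\label{proofs}
\subsection{The Seiberg--Witten invariants.}
\noindent{\bf Proof of Theorem~\ref{main}.}
Take $n=1$ for $S^2\times S^2$ and $n=0$ for $\CP\#\CPb$.
By Proposition~\ref{std}, $X_0$ is the standard manifold $X$.
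Property 3 was shown in Section~\ref{constr}.

Put $Z=M-\nu(L)=X_0-\nu(\Lambda)$.
The punctured torus $L^*$ shows that $m=0$ in $H_1(Z)$.
So $H_1(M)=H_1(Z)$, and this group is generated by $u$.
The tori $L,L^*$ span a hyperbolic plane in $H_2(M)$ on which $[\omega]$ vanishes.
Hence $b_2(M)>2$, and $\chi(M)=4$ forces $H_1(M)={\mathbb Z}$.
Thus the meridian $u$ of $\Lambda$ has infinite order in $H_1(Z)$, so $\Lambda$ is null-homologous.
The manifolds $X_k$ are the $1/k$-surgeries along $(\Lambda,m)$.
Torus surgery preserves the signature, so $M$ has signature $0$ and $b^+(M)=2$.

Every class of $H_2(X_0)$ is represented in $Z$.
Hence the intersection form of $X_k$, which has rank $2$, is that of $X_0$.
Proposition~\ref{pi1} and Freedman's theorem \cite{Fr} give property 1.

For either orientation of $X_k$ we have $b^+=b^-=1$.
A characteristic class $\kappa$ with $\kappa^2=8$ has formal dimension $0$, and is not orthogonal to any class of positive square.
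So the small perturbation invariant $SW_{X_k}(\kappa)$ does not depend on the metric.
It vanishes for $k=0$, since $X$ has positive scalar curvature.
The product formula of Morgan--Mrowka--Szab\'o \cite{MMS}, in the form used in \cite{FPS}, says
$$SW_{X_k}(\kappa)=SW_{X_0}(\kappa)\pm k\sum_{i\in{\mathbb Z}}SW_M(\kappa_M+2i[L]),$$
where $\kappa$ and $\kappa_M$ agree on $Z$.
Let $I(X_k)$ be the sum of $|SW_{X_k}(\kappa)|$ over both orientations and over the finitely many characteristic classes of square $8$.
This is an invariant of the unoriented smooth manifold.
By the formula, $I(X_k)=|k|\,I_0$ for a constant $I_0$.

It remains to show $I_0\ne0$.
The canonical class $K$ of $M$ has square $8$.
It vanishes on $\partial\nu(L)$, because $L$ is Lagrangian.
So it occurs as $\kappa_M$ for some $\kappa$ of square $8$.
By Taubes's theorems \cite{T}, $SW_M(K)=\pm1$, and $\pm K$ are the only basic classes whose pairing with $[\omega]$ is $\pm K\cdot[\omega]$.
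All classes $K+2i[L]$ have the same pairing with $[\omega]$.
None of them equals $-K$, since $K^2\neq0$ and $[L]^2=0$.
So the sum over $i$ is $\pm1$, and $I_0\ge1$.
This proves property 2.
\hfill$\Box$

\subsection{One stabilization.}
\noindent{\bf Proof of Theorem~\ref{stab}.}
We use round handles as in \cite{BS}.
Write $Z(\gamma)$ for the filling of $Z$ which kills $\gamma$, and give linear curves in $\partial Z=T^3$ their translation invariant framing.
If $\gamma,\gamma'$ is a basis of $\gen{u,m}$, then $Z(\gamma)$ and $Z(\gamma')$ are related by a round 2-handle.
Splitting it into a 2-handle and a 3-handle, we see that
\begin{equation}\label{round}
Z(\gamma)\text{ surgered along }\gamma'\ \cong\ Z(\gamma')\text{ surgered along }\gamma .
\end{equation}

Since $X_k$ is simply connected, a loop surgery adds a summand $S^2\times S^2$ or $\CP\#\CPb$.
If $X_k$ is not spin, the two results are diffeomorphic \cite{W}.
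If $X_k$ is spin, the surgery along $m$ adds $S^2\times S^2$, because the punctured $L^*$ closes up to a torus of square $0$ dual to the belt sphere.
The other framing of $m$ then adds $\CP\#\CPb$.

Take $\gamma=u-km$ and $\gamma'=u-(k+1)m$ in (\ref{round}).
On each side the loop is isotopic to $\pm m$ with its framing changed by one twist.
Hence $X_k\#\CP\#\CPb\cong X_{k+1}\#\CP\#\CPb$.
This proves the first statement, and also the second one when $X$ is not spin.

Now let $X$ be spin, and take $\gamma=u-km$ and $\gamma'=m$.
Then $X_k\#S^2\times S^2$ is the surgery of $M$ along $u-km$.
In $M$ this loop is isotopic to $u$, with the framing changed by $k$ twists.
So the result depends only on the parity of $k$.
\hfill$\Box$\\

We finish with two questions which remain open here.
\begin{question}
For $X=S^2\times S^2$, is $X_1\#S^2\times S^2$ diffeomorphic to $\#^2S^2\times S^2$?
\end{question}
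\begin{question}
Does $X_k$, $k\neq0$, have a handle decomposition without 1-handles?
\end{question}

\end{document}
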